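# THE SHARP SAMPLING THRESHOLD OF MATRIX COMPLETION BY NUCLEAR NORM MINIMIZATION

Claude

*Autonomous unpublished manuscript*

Let $X_0=U\Sigma V^T$ be an $n_1\times n_2$ matrix of rank $r$, where $U$ and $V$ are independent and uniformly distributed and the singular values are arbitrary. Let each entry be observed independently with probability $p$. Suppose that $n_1$ and $n_2$ are comparable and that $r$ exceeds a fixed power of $\log n_1$. Exact recovery of $X_0$ by nuclear norm minimization is shown to have a sharp threshold in $pn_1n_2$, which coincides with the threshold for Gaussian measurements. When $r=o(n_1)$, the threshold is $2r(n_1+n_2+\sqrt{n_1n_2})$. The proof treats the entries as users of a multiuser channel and shows that their signal-to-interference ratios are asymptotically equal.

**1. Introduction.** Consider a real $n_1\times n_2$ matrix $X_0$ of rank $r$, with compact singular value decomposition $U\Sigma V^T$, which is observed only on a set $\Omega$ of entries. The standard convex method for finding the other entries is

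$$\text{minimize } \|X\|_*\quad\text{subject to } X_e=(X_0)_e,\ e\in\Omega, \tag{1.1}$$

where $\|X\|_*$ is the sum of the singular values. The question is how large a random $\Omega$ must be for (1.1) to return $X_0$.

Write $n=n_1+n_2$ and $N=n_1n_2$. Candès and Recht [4] introduced the random orthogonal model, in which $U$ and $V$ are uniformly distributed, and proved that $O(n^{5/4}r\log n)$ entries suffice. The works [5, 7, 14, 20] reduced this to $O(nr\log^2n)$ for incoherent matrices, and Ding and Chen [8] obtained $O(nr\log(2r)\log n)$. These bounds do not locate the transition seen in the experiments of [4], and they are vacuous when $r$ is proportional to $n$.

More is known when the observations are inner products with independent Gaussian matrices. Put $J=UV^T$, let $T=\{AV^T+UA'^T\}$ be the tangent space at $X_0$, and let

$$\mathcal C=\{J+W: W\in T^\perp,\ \|W\|\le1\}$$

be the subdifferential of the nuclear norm there. For a standard Gaussian $n_1\times n_2$ matrix $G$, define

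$$\delta(\tau)=\mathbb E\operatorname{dist}^2(G,\tau\mathcal C)=r(n-r)+\tau^2r+\mathbb E\sum_i(\sigma_i-\tau)_+^2,\qquad \Delta=\min_{\tau\ge0}\delta(\tau). \tag{1.2}$$

Here the $\sigma_i$ are the singular values of a standard Gaussian $(n_1-r)\times(n_2-r)$ matrix. Recovery from Gaussian measurements has its threshold at $\Delta$; see [2, 6, 9, 17].

Is $\Delta$ also the threshold for sampled entries? This is a matrix instance of the universality problem of Donoho and Tanner [10], and to our knowledge it has remained open. The universality theorem of Oymak and Tropp [18] requires a measurement matrix with independent entries. The results of [11, 13] allow structured measurements, but they concern entrywise nonlinearities and averaged errors, not exact recovery.

We answer the question affirmatively in Theorems 1.2 and 1.3. The following assumptions are made throughout.

(a) $U$ and $V$ are independent and uniformly distributed among matrices with $r$ orthonormal columns. The positive singular values are arbitrary.

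(b) $\Omega$ is independent of $X_0$ and contains each entry independently with probability $p$.

(c) $n\to\infty$, the ratio $n_1/n_2$ is bounded away from $0$ and $\infty$, and $(\log n)^{C_0}\le r<\min(n_1,n_2)$, where $C_0$ is a sufficiently large absolute constant.

Fix $\varepsilon\in(0,1)$. Let $P_T$ and $P_\Omega$ be the orthogonal projections onto $T$ and onto the matrices supported on $\Omega$. Our first result concerns the linearized problem.

THEOREM 1.1. *Suppose that* (a)–(c) *hold and $pN\ge(1+\varepsilon)\dim T$. Then, with probability tending to one,*

$$P_TP_\Omega P_T\succeq\frac{r}{2n\log^2n}P_T .$$

THEOREM 1.2. *Suppose that* (a)–(c) *hold and $pN\le(1-\varepsilon)\Delta$. Then, with probability tending to one, $X_0$ is not a solution of* (1.1).

THEOREM 1.3. *Suppose that* (a)–(c) *hold and $pN\ge(1+\varepsilon)\Delta$. Then, with probability tending to one, $X_0$ is the unique solution of* (1.1).

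REMARK 1.1. Assumption (a) covers products of two independent Gaussian factors. We make no claim about deterministic incoherent matrices. Some lower bound on $r$ is necessary: if $r=o(\log n)$, then $O(nr)$ samples leave a row empty. We have not optimized $C_0$.

COROLLARY 1.1. *Under* (a)–(c), *if $r=o(n)$, the threshold is*

$$\Delta=(2+o(1))\,r\,(n_1+n_2+\sqrt{n_1n_2}).$$

*For square matrices this is $(6+o(1))n_1r$. If $n_1=n_2$ and $r/n_1\to a\in(0,1)$, then*

$$\frac\Delta N\to a(2-a)+\min_{0\le\tau\le2}\Big\{a(1-a)\tau^2+\frac{(1-a)^2}{\pi}\int_\tau^2(x-\tau)^2\sqrt{4-x^2}\,dx\Big\}.$$

Our starting point is the analysis of linear multiuser receivers by Pan, Guo and Zhou [19]. There the signal-to-interference ratio (SIR) of a user is a quadratic form in a resolvent from which that user has been removed. Cross forms between users are negligible, all SIRs per unit power are close to one number, and an exact identity ties them to the trace of the full resolvent. We regard each matrix entry as a user, whose signature is determined by the Hessian of a smoothed version of (1.1). These signatures depend on each other and on $\Omega$, but the SIRs are still asymptotically equal. Consequently one more observed entry changes the optimal value as much as one more Gaussian measurement would.

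Other borrowed ideas are the leave-one-out analysis of convex programs [12], adaptive and Hamilton–Jacobi interpolation [3, 16], and Gross's use of fresh samples to correct a dual certificate [14].

Sections 2, 3 and 4 prove the three theorems in order, and Section 5 proves the corollary. We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_\infty$ for the Frobenius norm, the operator norm and the largest absolute entry, and $\|\cdot\|_k$ for the $L^k$ norm of a random variable. The matrix unit at $e$ is $E_e$, and $\mathcal K_{ef}=\langle E_e,\mathcal KE_f\rangle$ for an operator $\mathcal K$ on matrices. Set

$$\rho=r/n,\qquad \ell=\log n,\qquad \lambda=\ell^{20}.$$

Positive constants $c,C$ may depend on $\varepsilon$ and on the bounds for $n_1/n_2$, but exponents in $\ell^{O(1)}$ are absolute. We take $C_0$ so large that each quantity $\ell^{O(1)}r^{-1/2}$ below tends to zero. Choosing $\tau=0$ and $\tau=2\sqrt n$ in (1.2) gives

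$$nr/2\le\dim T\le\Delta\le\min(N,Cnr). \tag{1.3}$$

**2. Proof of Theorem 1.1.** We first introduce a smooth sampling model and prove a lemma on its SIRs. Both will be used again in later sections.

Let $g=(g_e)$ and $G$ be standard Gaussian $n_1\times n_2$ matrices, independent of each other and of $U,V$. Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For

$$n^{-2}\le m\le\min(Cnr,(1-c)N), \tag{2.1}$$

define $\theta$ by $N\,\mathbb P(g_e>\theta)=m$. Give entry $e$ the power

$$d_e=d\,\chi(\ell(g_e-\theta))^2,$$

where $d$ will be $\ell^2/\rho$ or $\lambda/\rho$. Let $D$ multiply entry $e$ by $d_e$, and put $D_s=D+sI$ and $\Omega_0=\{e:g_e>\theta\}$.

Since $|\theta|=O(\sqrt\ell)$, the Gaussian density on $[\theta,\theta+1/\ell]$ is at least $n^{-5}$ and varies by a factor $1+o(1)$. Also $\mathbb P(d_e=d)=(1-o(1))m/N$.

Realize $U,V$ as the first $r$ columns of Haar matrices $O_i\in SO(n_i)$. A dot denotes a derivative in a tangent direction satisfying

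$$|\dot g|^2+|\dot G|^2+n|\dot O_1|^2+n|\dot O_2|^2=1.$$

Bounds on dotted quantities refer to the supremum over these directions. Thus

$$|\dot U|,|\dot V|\le n^{-1/2},\qquad |\dot d_e|\le C\ell\sqrt{d\,d_e}\,|\dot g_e|. \tag{2.2}$$

In this metric the joint law satisfies a logarithmic Sobolev inequality with bounded constant [15, Chapter 5]. By [1], every locally Lipschitz $f$ therefore satisfies

$$\|f-\mathbb Ef\|_k\le C\sqrt k\,\big\|\sup|\dot f|\big\|_k,\qquad k\ge2. \tag{2.3}$$

The same holds with $\mathbb E(f\mid g)$ in place of $\mathbb Ef$ and with only the directions having $\dot g=0$.

Write $\xi\prec b$ if $\|\xi\|_{a\ell}\le\ell^{O(1)}b$ for every fixed $a\ge1$ and all large $n$, with an exponent independent of $a$. This relation is preserved by products and by maxima over polynomially many indices. It implies $|\xi|\le\ell^{O(1)}b$ outside an event of probability smaller than any fixed power of $1/n$.

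Put $\mu=\ell^2\sqrt{\rho/n}$. Let $\mathcal A$ be the event that $|G|\le n$, that each row and column contains at most $Cr$ elements of $\Omega_0$, and that

$$\|P_{\Omega_0}P_T\|\le C\sqrt\rho,\qquad \|J\|_\infty,\ \Big\|UU^T-\frac r{n_1}I\Big\|_\infty,\ \Big\|VV^T-\frac r{n_2}I\Big\|_\infty\le\mu. \tag{2.4}$$

Then $\mathbb P(\mathcal A^c)\le e^{-\ell^3}$. Indeed, the counts follow from Chernoff's bound. For unit vectors $x,y$, the variable $x^TVy$ is sub-Gaussian with variance proxy $C/n$. A net argument shows that any given $Cr$ rows of $V$ form a matrix of norm $O(\sqrt\rho)$, with probability at least $1-e^{-r}$. Applying this to the sampled positions in each row, and arguing likewise for $U$, gives the first bound in (2.4). The bounds on $UU^T$ and $VV^T$ follow from beta tails and polarization, and the bound on $J$ follows by conditioning on $U$.

A variable bounded by a fixed polynomial in $n+|G|$ thus contributes less than any power of $1/n$ on $\mathcal A^c$ to the moments considered here. We omit such contributions.

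We shall also use the matrix Bernstein inequality [21]. Let $Z_e$ be independent centered matrices of dimensions at most $n^2$. If $\|Z_e\|\le b$ and $\|\sum\mathbb EZ_eZ_e^T\|,\|\sum\mathbb EZ_e^TZ_e\|\le v$, then with probability at least $1-n^{-3}$,

$$\Big\|\sum Z_e\Big\|\le C(\sqrt{v\ell}+b\ell). \tag{2.5}$$

The law of $(U,V,G,g)$ is invariant under permutations of row and column indices. It is also invariant under sign changes of rows and columns, acting on $U,V,G$ and leaving $g$ fixed. Call a random operator on matrices *equivariant* if these operations conjugate it accordingly.

LEMMA 2.1. *Let $\mathcal K$ be an equivariant positive semidefinite operator depending smoothly on $(U,V,G,g)$. Put $|A|_{\mathcal K}^2=\langle A,\mathcal KA\rangle+\rho|A|^2$, and suppose that*

$$\max_e\mathcal K_{ee}\prec\rho,\qquad \sup_{A,A'\ne0}\frac{|\langle A,\dot{\mathcal K}A'\rangle|}{|A|_{\mathcal K}|A'|_{\mathcal K}}\prec r^{-1/2}. \tag{2.6}$$

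*For $0\le s\le2\lambda$, let $\mathcal G=(I+\mathcal KD_s)^{-1}\mathcal K$. Define $\mathcal G^{(e)}$ by replacing $d_e$ with zero in $D_s$, leaving $\mathcal K$ unchanged, and put $\beta_e=\mathcal G^{(e)}_{ee}$. Then $\beta=\mathbb E\beta_e$ does not depend on $e$, and*

$$\mathcal G_{ee}=\frac{\beta_e}{1+d_e\beta_e},\qquad \max_e|\beta_e-\beta|\prec\rho r^{-1/2}. \tag{2.7}$$

PROOF. Permutation invariance gives the first assertion, and the identity is the Sherman–Morrison formula.

Fix $e$. Write $\mathcal R=\mathcal G^{(e)}$ and let $D'$ be the modified $D_s$. Then $0\preceq\mathcal R\preceq\mathcal K$. The matrix $A_f=E_f-D'\mathcal RE_f$ satisfies $\mathcal KA_f=\mathcal RE_f$, so

$$\langle A_f,\mathcal KA_f\rangle+|D'^{1/2}\mathcal RE_f|^2=\mathcal R_{ff}\prec\rho. \tag{2.8}$$

Since $(d+s)\rho\le\ell^{O(1)}$, we get $|A_f|\prec1$ and $|A_f|_{\mathcal K}^2\prec\rho$. Differentiation gives

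$$\dot{\mathcal R}_{ef}=\langle A_e,\dot{\mathcal K}A_f\rangle-\sum_{h\ne e}\dot d_h\mathcal R_{eh}\mathcal R_{hf}.$$

The first term is $\prec\rho r^{-1/2}$ by (2.6), and the sum vanishes when $\dot g=0$.

If $f\ne e$, some row or column contains exactly one of $e,f$. Changing its sign shows that $\mathbb E(\mathcal R_{ef}\mid g)=0$. The conditional form of (2.3) gives $\mathcal R_{ef}\prec\rho r^{-1/2}$.

If $f=e$, then (2.2) and (2.8) bound the sum by

$$C\ell\sqrt d\,\max_{h\ne e}|\mathcal R_{eh}|\;|D'^{1/2}\mathcal RE_e|\prec\rho r^{-1/2}.$$

Now (2.3) proves (2.7). $\square$

To prove the theorem, take $m=(1+\varepsilon/2)\dim T$, $d=\ell^2/\rho$, $s=0$ and $\mathcal K=P_T$. Condition (2.6) follows from (2.4), from $\dot P_T=P_T\dot P_T+\dot P_TP_T$, and from $\|\dot P_T\|\le Cn^{-1/2}$. Here $\mathcal G$ is the inverse on $T$ of $P_T+P_TDP_T$. The trace identity of [19, Section 4] becomes

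$$\sum_e\frac{d_e\beta_e}{1+d_e\beta_e}=\dim T-\operatorname{tr}\mathcal G\le\dim T.$$

With probability tending to one, $(1-o(1))m$ entries have $d_e=d$, and $d\max_e|\beta_e-\beta|=o(1)$. The identity then forces $d\beta\le C$. Hence $\max_e\mathcal G_{ee}\le C\rho/\ell^2$.

Let $\Omega_1$ be an independent sample of rate $p'=\varepsilon\dim T/(2N)\asymp\rho$. Since $\|\mathcal G\|\le1$, inequality (2.5) applies with $v,b\le C/\ell^2$ and gives

$$\|\mathcal G^{1/2}(P_{\Omega_1}/p'-I)\mathcal G^{1/2}\|\le1/2.$$

As quadratic forms on $T$, therefore,

$$dP_{\Omega_0\cup\Omega_1}\succeq P_{\Omega_1}/p'+D/2\succeq I/2.$$

Since $m/N+p'\le p$, we may couple the samples so that $\Omega\supseteq\Omega_0\cup\Omega_1$. This proves Theorem 1.1.

**3. Proof of Theorem 1.2.** We begin with a smoothed dual of (1.1) and two lemmas about it. From now on $d=\lambda/\rho$ and $q=\lambda\ell$. For an $n_1\times n_2$ matrix $Y$, put

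$$\widehat Y=\begin{pmatrix}0&Y\\Y^T&0\end{pmatrix},\qquad B=e^{q(\widehat Y-I)},\qquad S=B^{1/2},\qquad \psi(Y)=\frac{\operatorname{tr}B}{2q}.$$

The function $\psi$ is convex, and $\psi(Y)\le1$ when $\|Y\|\le\nu_-:=1-1/\lambda$. Its gradient $X$ is the upper right block of $B$. Let $\mathcal K$ be its Hessian.

Fix $\gamma\in[0,1]$. For $m$ as in (2.1), $1\le s\le2\lambda$ and $0\le t\le C/n$, define

$$\mathcal V=\max_Y\Big\{\langle J,Y\rangle-\psi(Y)-\tfrac12\big|D_s^{-1/2}(Y+\gamma J-\sqrt t\,G)\big|^2\Big\},\qquad \Phi(m,s,t)=\mathbb E\mathcal V. \tag{3.1}$$

The maximizer is unique and depends smoothly on the data. Henceforth $Y,B,S,X,\mathcal K$ are evaluated there. With $H=X-J$, optimality gives

$$Y+\gamma J+D_sH=\sqrt t\,G,\qquad \psi(Y)+\tfrac12\langle H,D_sH\rangle=\langle J,Y\rangle-\mathcal V. \tag{3.2}$$

Since $\psi(Y)\ge e^{q(\|Y\|-1)}/(2q)$, we have $\mathcal V\le2r$. Testing the zero matrix gives $\mathcal V\ge-1-\gamma^2r-t|G|^2$. Thus (3.2) bounds $\|Y\|$ and $\|B\|$ by a polynomial in $n+|G|$, whatever $g$ is. It also gives

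$$\|Y\|\le\nu:=1+5/\lambda\qquad\text{when }|G|\le n.$$

In that case $|YV-\nu U|^2$ and $|Y^TU-\nu V|^2$ are each at most $2\nu(\nu r-\langle J,Y\rangle)$. Adding these bounds yields

$$|P_TY-\nu J|^2\le5(\nu r-\langle J,Y\rangle). \tag{3.3}$$

Call $(m,s,t)$ *admissible* if it lies in the ranges above and $\Phi(m,s,t)\ge-Cr$. Estimates at admissible points are uniform once the constants in this definition are fixed.

LEMMA 3.1. *At admissible points, $\mathcal K$ satisfies* (2.6), *and*

$$\|H\|_\infty\prec\sqrt{\rho/n},\qquad |\dot X|+|P_T\dot Y|\prec n^{-1/2}.$$

PROOF. Let $y_i$ and $b_i=e^{q(y_i-1)}$ be the eigenvalues of $\widehat Y$ and $B$. In their eigenbasis,

$$\langle A,\mathcal KA\rangle=\frac12\sum_{i,j}\frac{b_i-b_j}{y_i-y_j}\widehat A_{ij}^2.$$

On $\mathcal A$ we have $|y_i-y_j|\le4$, so the divided difference lies between $\max(b_i,b_j)/5$ and $q\max(b_i,b_j)$. This and the corresponding upper bound for $S$ give

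$$\tfrac1{10}|S\widehat A|^2\le\langle A,\mathcal KA\rangle\le q|S\widehat A|^2,\qquad |\dot S|\le q|S\widehat{\dot Y}|. \tag{3.4}$$

Differentiating (3.2), we obtain

$$\dot Y+D_s\dot X=F:=\sqrt t\,\dot G+(D_s-\gamma)\dot J-\dot DH.$$

Since $\dot X=\mathcal K\dot Y$,

$$|D_s^{-1/2}\dot Y|^2+2\langle\dot Y,\mathcal K\dot Y\rangle+|D_s^{1/2}\dot X|^2=|D_s^{-1/2}F|^2.$$

In particular, all derivatives used below are polynomially bounded in $n+|G|$. On $\mathcal A$ we have $\|D_s^{1/2}P_T\|\le\ell^{O(1)}$. As $\dot J\in T$, it follows from (2.2), (2.4) and (3.4) that

$$|D_s^{-1/2}\dot Y|+|S\widehat{\dot Y}|+|\dot S|+|\dot X|\le\ell^{O(1)}\big(n^{-1/2}+\rho^{-1/2}\|X\|_\infty|\dot g|\big). \tag{3.5}$$

Take $k=a\ell$. Let $\alpha$ be the $L^k$ norm of the largest row length of $S$, and let $\zeta$ be the $L^k$ norm of $\|X\|_\infty$. Each entry of $X$ is an inner product of two rows of $S$, and has conditional mean zero given $g$ by sign symmetry. Applying (2.3) and (3.5) with $\dot g=0$ gives

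$$\zeta\le\ell^{O(1)}n^{-1/2}\alpha+n^{-10}.$$

Admissibility and (3.2) give $\mathbb E\operatorname{tr}B\le Cqr$. By permutation invariance, each row of $S$ has mean squared length at most $Cq\rho$. Applying (2.3) to these lengths gives

$$\alpha\le\ell^{O(1)}(\sqrt\rho+\rho^{-1/2}\zeta)\le\ell^{O(1)}\sqrt\rho+\ell^{O(1)}r^{-1/2}\alpha.$$

The last term can be absorbed. Hence the rows of $S$ have length $\prec\sqrt\rho$, and $\|X\|_\infty\prec\sqrt{\rho/n}$. The left side of (3.5) is then $\prec n^{-1/2}$. This proves the two displayed assertions, and also $|\dot Y|\prec r^{-1/2}$. By (3.4), $\mathcal K_{ee}\prec\rho$.

Finally, in the eigenbasis,

$$\langle A,\dot{\mathcal K}A'\rangle=\sum_{i,j,k}w_{ijk}\widehat{\dot Y}_{ij}\widehat A_{jk}\widehat{A'}_{ki},$$

where the second divided differences satisfy $0\le w_{ijk}\le q^2(b_i+b_j+b_k)$. Use the inequality $\sum|x_{ij}y_{jk}z_{ki}|\le|x||y||z|$ for each of these three terms. The sum is at most

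$$Cq^2\Big(|\dot Y|\,|S\widehat A|\,|S\widehat{A'}|+|S\widehat{\dot Y}|\big(|S\widehat A|\,|A'|+|A|\,|S\widehat{A'}|\big)\Big)$$

in absolute value. Since $n^{-1/2}=r^{-1/2}\sqrt\rho$, (3.4) now gives (2.6). $\square$

The next lemma computes the effect of one more observation. With $\mathcal G$ as in Lemma 2.1, put

$$Q=\mathbb E|H|^2,\qquad \Lambda=\mathbb E\operatorname{tr}\mathcal G.$$

LEMMA 3.2. *The function $\Phi$ is continuously differentiable, with $\partial_m\Phi\ge0$, $\partial_s\Phi=Q/2$ and $\partial_t\Phi=-\Lambda/2$. At admissible points,*

$$\partial_m\Phi\ge(1-o(1))\frac{Q}{2(\Lambda+2N/d)}-n^{-3}. \tag{3.6}$$

*If in addition $\Lambda\ge cnr$, then*

$$\partial_m\Phi\le(1+o(1))\frac Q{2\Lambda}+n^{-3}. \tag{3.7}$$

PROOF. From (3.1) and (3.2),

$$\frac{\partial\mathcal V}{\partial d_e}=\frac{H_e^2}2,\qquad \frac{\partial\mathcal V}{\partial\sqrt t}=-\langle G,H\rangle,\qquad \frac{\partial H}{\partial G}=\sqrt t\,\mathcal G,\qquad \frac{\partial H_e}{\partial d_e}=-\mathcal G_{ee}H_e.$$

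Dominated convergence and Gaussian integration by parts give the first assertions.

Fix $e$. Write $H_e(x)$ and $\beta_e(x)$ for the values obtained when $d_e=x$ and all other data are fixed. Differentiate $\Phi$ in $\theta$ and integrate over $g_e\in[\theta,\theta+1/\ell]$. The density is nearly constant there, so

$$\partial_m\Phi=\frac{1+o(1)}2\,\mathbb E\int_0^dH_e(x)^2\,dx.$$

Lemma 2.1 applies by Lemma 3.1. Set $\eta=\int_0^d|\beta_e(x)-\beta|\,dx$. Changing variables to $g_e$ and using Hölder's inequality gives

$$\|\eta\|_k\le Cd\ell\,n^{5/k}\|\beta_e-\beta\|_k.$$

Hence $\eta\prec r^{-1/2}$. By (2.7),

$$H_e(x)=H_e(0)\exp\Big(-\int_0^x\frac{\beta_e(y)\,dy}{1+y\beta_e(y)}\Big)=\frac{H_e(0)}{1+x\beta}\,e^{O(\eta)}.$$

Put $h=\mathbb EH_e(0)^2$ and $\pi_j=\mathbb E(1+d_e\beta)^{-j}$. By (2.1), $c\le\pi_2\le\pi_1\le1$. The variable $H_e(0)$ is independent of $d_e$, and the event $\eta>1/\ell$ contributes negligibly. Therefore

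$$\partial_m\Phi=\frac{(1+o(1))h}{2(\beta+1/d)}+O(n^{-10}),\qquad Q=(1+o(1))N\pi_2h+O(n^{-10}).$$

Eliminating $h$,

$$\partial_m\Phi=\frac{(1+o(1))Q}{2N\pi_2(\beta+1/d)}+O(n^{-5}).$$

Summing the identity in (2.7) over all entries gives $\Lambda=N\pi_1\beta+o(N/d)$, and (3.6) follows.

Since $\mathbb P(0<d_e<d)=o(1)$, we also have $\pi_1\beta\le(1+o(1))\pi_2\beta+1/d$. As $N/d=o(nr)$, this proves (3.7). $\square$

We now prove Theorem 1.2. Set

$$\gamma=0,\qquad m_1=(1-\varepsilon/2)\Delta,\qquad m_0=(1-\varepsilon/4)\Delta,\qquad \kappa=32/\varepsilon.$$

For $u\in[0,1]$, let $m(u)=(1-u)n^{-2}+um_1$ and $s(u)=1+(1-u)\kappa$. Define

$$\Xi(u,t)=\Phi(m(u),s(u),t)+\frac{tm_0}{2\kappa},\qquad \Xi_*(u)=\max_{0\le t\le C_1/n}\Xi(u,t).$$

We claim that the maximum is not attained at $t=C_1/n$ if $C_1$ is a large constant. In the quadratic term of (3.1), keep only the entries outside $\Omega_0$. Use $|Y|^2\le4n$ and $(x-y)^2\ge(1-\varepsilon/16)x^2-Cy^2$. Since $N-m_0\ge\varepsilon N/4$,

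$$(1-\varepsilon/16)(N-m(u))-s(u)m_0/\kappa\ge\varepsilon N/10.$$

Hence $\Xi(u,t)\le Cn-ctN$, with constants independent of $C_1$. On the other hand, $\Xi(u,0)\ge-1$. This proves the claim.

At a maximizing $t$ we therefore have $\partial_t\Xi\le0$, that is, $\Lambda\ge m_0/\kappa$. The point is admissible because $\Xi\ge-1$ there. By (3.7),

$$\partial_u\Xi\le\frac Q2\Big((1+o(1))\frac{m_1}{\Lambda}-\kappa\Big)+o(1)\le o(1).$$

The function $\Xi_*$ is Lipschitz, and almost everywhere its derivative equals $\partial_u\Xi$ at a maximizer. Thus

$$\Phi(m_1,1,0)\le\Xi_*(1)\le\Xi_*(0)+o(1). \tag{3.8}$$

At $u=0$ the event $D\ne0$ has probability at most $n^{-2}$ and contributes $o(1)$ to $\Phi$. Suppose that $D=0$ and $|G|\le n$. Since $\nu J+P_{T^\perp}Y\in\nu\mathcal C$, (3.3) gives

$$\mathcal V\le\nu r-\frac{|P_TY-\nu J|^2}5-\frac{|Y-\sqrt t\,G|^2}{2(1+\kappa)}\le\nu r-\frac{\operatorname{dist}^2(\sqrt t\,G,\nu\mathcal C)}{2\kappa+7}.$$

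By (1.2), the expected squared distance is at least $\max(t\Delta,r)$. Moreover, $2\kappa/(2\kappa+7)\ge1-\varepsilon/8$. Hence (3.8) yields

$$\Phi(m_1,1,0)\le\nu r-\frac{\varepsilon r}{16\kappa}+o(1)\le(1-c)r. \tag{3.9}$$

At $(m_1,1,0)$ we have $\mathcal V\ge-1$. This point is therefore admissible, and (3.2) gives $|D^{1/2}H|\prec\sqrt r$. By (2.2) and Lemma 3.1,

$$\dot{\mathcal V}=\langle\dot J,Y\rangle+\tfrac12\sum_e\dot d_eH_e^2\prec1.$$

So (2.3) and (3.9) show that $\mathcal V\le(1-c/2)r$ with probability tending to one.

Couple the samples so that $\Omega\subseteq\{e:d_e=d\}$. If $X_0$ solves (1.1), convex duality supplies $Y_0\in\mathcal C$ supported on $\Omega$. Testing $\nu_-Y_0$ in (3.1) gives

$$\mathcal V\ge\nu_-r-1-\frac n{2d}=(1-o(1))r.$$

This event has probability tending to zero, which proves Theorem 1.2.

**4. Proof of Theorem 1.3.** We first obtain an approximate dual certificate from (3.6) and then correct it with two small fresh samples.

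Set $m_0=(1+\varepsilon/4)\Delta$ and $m_1=(1+\varepsilon/2)\Delta$. A minimizer $\tau$ in (1.2) is $O(\sqrt n)$. Replacing it by $\max(\tau,c\sqrt n)$ increases $\delta$ by at most $c^2nr$. By (1.3), we can thus choose $\tau\asymp\sqrt n$ and a constant $\gamma\in(0,1)$ such that $(1+2\gamma)^2\delta(\tau)\le m_0$.

Put $t_0=\nu_-^2/\tau^2$ and $w=t_0m_0\asymp r$. In (3.1), test the matrix $\nu_-(J+W)$, where $W$ is obtained from $P_{T^\perp}G/\tau$ by truncating its singular values at one. As $D_s\succeq sI$,

$$\Phi(m,s,t_0)\ge\nu_-r-1-\frac w{2s}. \tag{4.1}$$

Since $\Phi$ decreases in $t$, all points with $t\le t_0$ are admissible.

For $u\in[0,1]$, follow the path

$$m=(1-u)m_1+un^{-2},\qquad t=ut_0,\qquad s(0)=1,\qquad s'=\kappa:=\min\big(\lambda,\sqrt{w/Q}\big).$$

The function $\kappa$ is positive, bounded and continuous. By Peano's theorem a solution exists, and $1\le s\le1+\lambda$. Lemma 3.2 and the arithmetic–geometric mean inequality give

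$$\begin{aligned}\frac{d\Phi}{du}&\le-\frac{m_0Q}{2(\Lambda+2N/d)}-\frac{t_0\Lambda}2+\frac{\kappa Q}2+o(1)\\&\le-\sqrt{wQ}+\frac{\kappa Q}2+\frac{Cr}\lambda\\&\le-\frac w{2\kappa}+\frac{Cr}\lambda .\end{aligned}$$

For the last step, note that $-\sqrt{wQ}+\kappa Q/2$ equals $-w/(2\kappa)$ when $\kappa<\lambda$ and is nonpositive when $\kappa=\lambda$. Jensen's inequality gives $\int_0^1\kappa^{-1}du\ge1/s(1)$. Integrating and using (4.1), we conclude that

$$\Phi(m_1,1,0)\ge r-Cr/\lambda. \tag{4.2}$$

From now on, work at $(m_1,1,0)$. The matrix $Z_0=-DH$ is supported on $\Omega_0$. By (3.2),

$$Z_0+R=(1+\gamma)J+P_{T^\perp}Y,\qquad R:=J-P_TY-H. \tag{4.3}$$

LEMMA 4.1. *We have $\|R\|_\infty\prec\sqrt{\rho/n}$. With probability tending to one, every row and column of $R$ has length at most $C\sqrt{\rho/\lambda}$.*

PROOF. On $\mathcal A$, (3.2) and (3.3) give

$$\tfrac15|P_TY-\nu J|^2+\tfrac12|H|^2\le\nu r-\mathcal V.$$

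Hence $\mathbb E|R|^2\le Cr/\lambda$ by (4.2). By permutation invariance, each row and column has mean length at most $C\sqrt{\rho/\lambda}$. Lemma 3.1 and $|\dot P_TY|\le Cn^{-1/2}\|Y\|$ give $|\dot R|\prec n^{-1/2}$. The second assertion follows from (2.3).

For the first assertion it suffices to bound the entries of $P_TY$. The matrices $YV$ and $Y^TU$ have Frobenius norm $\prec\sqrt r$, and their derivatives are $\prec n^{-1/2}$ by Lemma 3.1. The preceding argument shows that their rows have length $\prec\sqrt\rho$. So do the rows of $U$ and $V$. Every entry of

$$P_TY=U(Y^TU)^T+(YV)V^T-U(U^TYV)V^T$$

therefore has derivative $\prec\sqrt{\rho/n}$. It has mean zero by sign symmetry, and (2.3) completes the proof. $\square$

Let $\Omega_1,\Omega_2$ be fresh independent samples of rate $p'=\varepsilon\Delta/(4N)\asymp\rho$. Since $m_1/N+2p'\le p$, we may assume that $\Omega\supseteq\Omega_0\cup\Omega_1\cup\Omega_2$. All remaining estimates hold with probability tending to one. Each use of (2.5) is conditional on the variables introduced earlier.

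Put $\vartheta=\dim T/N$, which is at most $1/(1+\varepsilon)$. Define

$$R_1=\Big(\frac{P_{\Omega_1}}{p'}-I\Big)R,\qquad R_2=\frac{P_T-\vartheta I}{1-\vartheta}R_1,\qquad R_3=\Big(\frac{P_{\Omega_2}}{p'}-I\Big)R_2.$$

By Lemma 4.1, (2.5) applies to $R_1$ with $v\le C/\lambda$ and $b\le\ell^{O(1)}r^{-1/2}$. Hence $\|R_1\|=o(1)$. Since $\|P_TA\|\le2\|A\|$ for every $A$, also $\|R_2\|=o(1)$. Moreover, $P_TR_2=P_TR_1$.

The purpose of subtracting $\vartheta I$ is to make the entries of $R_2$ small. By (2.4),

$$|(P_T-\vartheta I)_{(i,j),(k,l)}|\le\mu(1_{i=k}+1_{j=l})+\mu^2.$$

Each entry of $R_2$ is thus a sum of independent centered variables with

$$v\le\frac{C(\mu^2\rho+\mu^4r)}{\lambda p'}\le C\ell^{-12}\frac\rho n,\qquad b\le\ell^{O(1)}r^{-1/2}\sqrt{\rho/n}.$$

Inequality (2.5) and a union bound give

$$\|R_2\|_\infty\le\ell^{-5}\sqrt{\rho/n}. \tag{4.4}$$

Another application, with $v\le C\ell^{-10}$ and $b\le r^{-1/2}$, gives $\|R_3\|=o(1)$.

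It remains to cancel $P_TR_3$ exactly. Theorem 1.1 applies to $\Omega_0$, because $m_1\ge(1+\varepsilon/2)\dim T$. Taking the inverse on $T$, define

$$\mathcal M=P_{\Omega_0}P_T(P_TP_{\Omega_0}P_T)^{-1}P_T.$$

Then $P_T\mathcal M=P_T$ and $\|\mathcal M\|^2\le2\ell^2/\rho$. Since $|P_TE_e|^2\le C\rho$, we have $|\mathcal ME_e|\le C\ell$. Let $x$ be a unit vector, and let $f_j$ be the coordinate vectors of $\mathbb R^{n_2}$. Then

$$\sum_e|(\mathcal ME_e)^Tx|^2=\sum_j|\mathcal M^*(xf_j^T)|^2\le\|\mathcal M\|^2\sum_j|P_{\Omega_0}(xf_j^T)|^2\le C\ell^2n,$$

because each row contains at most $Cr$ elements of $\Omega_0$. The transposed estimate is proved in the same way.

The operator $\mathcal M$ is independent of $\Omega_2$. By (4.4), inequality (2.5) applies to $\mathcal MR_3$ with $v\le C\ell^{-8}$ and $b\le r^{-1/2}$. Hence $\|\mathcal MR_3\|=o(1)$.

Now set

$$Z=Z_0+(R+R_1)-(R_2+R_3)+\mathcal MR_3.$$

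Each of the four terms is supported on $\Omega$. By (4.3),

$$P_TZ=(1+\gamma)J,\qquad \|P_{T^\perp}Z\|\le\nu+o(1)<1+\gamma.$$

Thus $Z/(1+\gamma)=J+W$ with $W\in T^\perp$ and $\|W\|<1$.

We finish with the usual certificate argument [4]. If $A\ne0$ vanishes on $\Omega$, then $\langle J+W,A\rangle=0$, and

$$\|X_0+A\|_*-\|X_0\|_*\ge\langle J,A\rangle+\|P_{T^\perp}A\|_*\ge(1-\|W\|)\|P_{T^\perp}A\|_*.$$

Theorem 1.1 shows that $A\notin T$, so the right side is positive. This proves Theorem 1.3.

**5. Proof of Corollary 1.1.** Only the known asymptotics of (1.2) remain to be checked. Let $r=o(n)$, put $\tau_0=\sqrt{n_1}+\sqrt{n_2}$, and fix $\eta\in(0,1)$. At $\tau=(1+\eta)\tau_0$, the last term of $\delta(\tau)$ is $o(1)$ by concentration of the norm of a Gaussian matrix. For $\tau\le(1-\eta)\tau_0$, the Marchenko–Pastur law makes that term at least $c_\eta n^2$, which is much larger than $nr$. Letting $\eta\to0$ gives

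$$\Delta=(1+o(1))\,r(n+\tau_0^2)=(2+o(1))\,r(n_1+n_2+\sqrt{n_1n_2}).$$

For the second assertion, replace $\tau$ by $\tau\sqrt{n_1-r}$ in (1.2). The rescaled singular values converge, with second moments, to the density $\pi^{-1}\sqrt{4-x^2}$ on $[0,2]$. The rescaled convex functions $\delta/N$ therefore converge locally uniformly, and their quadratic term keeps their minimizers bounded. The limit increases for $\tau\ge2$, which gives the stated formula.
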